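\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,sectsty,times}
\usepackage[a4paper,hmargin=0.85in,vmargin=0.95in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}
\sectionfont{\large} \subsectionfont{\normalsize}
\allowdisplaybreaks

\begin{document}

\title{A Polynomial-Time Approximation Scheme for\\ General Profit Scheduling with Release Dates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study general profit scheduling. Jobs arrive over time at a single machine and may be preempted, and each job earns a profit given by its own non-increasing function of its completion time. The airplane refueling problem is the case in which all jobs arrive together and profits are inversely proportional to completion times. The unrestricted problem is the maximization counterpart of the general scheduling problem of Bansal and Pruhs.

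Earlier approximation schemes assume either that there are no release dates or that each job has a single deadline. To our knowledge, no scheme was known without these assumptions, even in quasi-polynomial time.

We give a randomized polynomial-time approximation scheme for arbitrary release dates, processing times and non-increasing profit functions, with no resource augmentation. The algorithm decomposes the timeline according to the slack of a near-optimal solution. It then divides each job's profit among layers of this decomposition, so that each layer can be optimized by a separate linear program even though the layers share jobs.
\end{abstract}

\section{Introduction}

We study how to schedule jobs whose value decays while they wait. A classical example is the airplane refueling puzzle of Gamow and Stern~\cite{GS58}, which amounts to sequencing jobs on one machine so as to maximize $\sum_j v_j/C_j$. Gamzu and Segev~\cite{GS19} designed a polynomial-time approximation scheme (PTAS) for this objective. They also pointed to the wider setting to which it belongs, where a network device transmits packets of time-dependent value. Packets, however, do not all arrive together, and they need not lose value at the same rate. Is there still an approximation scheme when every job has its own arrival time and its own decay curve?

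\head{Problem definition.} An instance of \emph{general profit scheduling} consists of $n$ jobs. Job $j$ has an integer release date $r_j\ge 0$, an integer processing time (or \emph{size}) $p_j\ge 1$, and a non-increasing profit function $f_j\ge 0$. Numbers are encoded in binary, and $f_j$ is rational-valued and can be evaluated in polynomial time at integers. The machine processes one job at a time, never before its release date, and may interrupt and resume jobs. Writing $C_j$ for the completion time of job $j$, the goal is to maximize
\[
\sum_{j=1}^n f_j(C_j)\ .
\]
We denote the optimum by $\opt$. Since profits are non-negative, it suffices to schedule a subset of the jobs and append the rest.

\head{Problem status.} Two restrictions have been studied closely. In the first, all release dates are zero, so preemption is of no use. This covers airplane refueling, which Harks~\cite{Harks26} recently proved NP-complete, and incremental knapsack, for which Aouad and Segev~\cite{AS20} gave a PTAS. With job-dependent profit functions it is the generalized incremental knapsack problem, for which Faenza, Segev and Zhang~\cite{FSZ23} obtained a $(1/2-\epsilon)$-approximation and a quasi-polynomial time scheme. In the second restriction, release dates are arbitrary but each $f_j$ has a single step. This is preemptive weighted throughput, which has a pseudo-polynomial algorithm due to Lawler~\cite{Lawler90} and a fully polynomial scheme due to Pruhs and Woeginger~\cite{PW07}. We are not aware of an earlier approximation scheme for the common generalization.

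\subsection{Our results}

{\bf Polynomial-time approximation scheme.} Our result removes both restrictions.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$, there is a randomized polynomial-time algorithm for general profit scheduling with release dates that returns a schedule of expected profit at least $(1-\epsilon)\cdot\opt$.
\end{theorem}

The theorem covers every problem listed above. It also covers latency-sensitive objectives with arrivals, such as $\sum_j v_j/(C_j-r_j)$, and jobs with any number of deadlines and rewards. No bound is placed on the ratios between sizes or between profits. A fully polynomial scheme is ruled out under standard assumptions, since incremental knapsack is strongly NP-hard~\cite{BSY13}. The degree of our polynomial is $2^{O(\epsilon^{-2}\log(1/\epsilon))}$, so the result concerns approximability and is not meant as a practical algorithm.

Section~\ref{sec:structure} describes the structure of near-optimal solutions, and Section~\ref{sec:ptas} gives the algorithm. Five lemmas are proved in Appendix~\ref{app:proofs}.

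\subsection{Related work}

Scheduling with arbitrary non-increasing profits has been studied mainly online, with resource augmentation~\cite{PS10,IM16}. For minimizing a sum of arbitrary non-decreasing costs, Bansal and Pruhs~\cite{BP14} gave an $O(\log\log(nP))$-approximation, where $P$ is the ratio of the largest size to the smallest. Armbruster, Rohwedder and Wiese gave a quasi-polynomial $(2+\epsilon)$-approximation~\cite{ARW26}, and a PTAS for weighted flow time~\cite{ARW23}. Such guarantees do not transfer to maximization. We do not address non-preemptive scheduling with release dates; see~\cite{AGTW26,CKK26} for recent algorithms in the single-deadline case.

Several of our tools are borrowed. Discarding a little profit to create slack comes from work on unsplittable flow on a path~\cite{GMWZ17}, and we implement it with a coloring theorem of Asinowski et al.~\cite{Asinowski13}. Remembering a constant number of large jobs resembles the cores of~\cite{FSZ23}. Randomly shifted dissections go back to~\cite{HM85,Arora98}, and sampling downward from a linear program on a tree to~\cite{GKR00}. The argument behind Lemma~\ref{lem:layers} is a discrete form of Carleson packing from harmonic analysis.

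\section{Technical Overview}

{\bf The difficulty.} With release dates, every time interval imposes a capacity constraint. Lawler's dynamic program handles these constraints when each job has one deadline. When a job has several possible deadlines, different subproblems may each schedule it and each collect its profit. A linear program avoids this double counting, but it cannot be rounded when a few jobs nearly fill an interval. Time cannot be rounded either, since a profit may vanish within one time unit.

\head{Combining the two approaches.} We use four ideas.
\begin{enumerate}
\item {\bf A hierarchy based on slack.} After discarding a small fraction of the profit, every interval has slack proportional to its load, not counting a constant number of jobs. We dissect the timeline by random grids, but avoid cutting the window of a large job until the grid is finer than its slack. These jobs, called \emph{pins}, are guessed, and all other jobs are treated fractionally.

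\item {\bf Layers.} A path in the hierarchy may contain too many pins to enumerate. We therefore cut the hierarchy into layers, each with a constant number of pins per path. The cuts can be chosen so that the volume below a cut is negligible at the scale of the cut.

\item {\bf Telescoping profits.} A layer is paid only for completing a job \emph{earlier than the end of its own part of the timeline}. The rest of the profit is left to higher layers, which schedule further copies of the job. Payments never overlap, and the copies fit because their volume is negligible. Thus, layers need not know which jobs other layers use.

\item {\bf Rounding once.} Each layer is described by a linear program, and dynamic programming combines their values. The number of layers is unbounded, so we cannot afford a loss per layer. Instead, we sample all layers together and subject each selected job to a single capacity test.
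\end{enumerate}

\section{The Structure of Near-Optimal Solutions}\label{sec:structure}

Fix an integer $k\ge 8/\epsilon$ that exceeds a suitable absolute constant, and let
\[
K=9k,\quad L=4K,\quad \delta=\frac1{4K},\quad \gamma=K^7,\quad m=2k(K+2),\quad B=\gamma^m,\quad b=B^5 .
\]
Only the milestones of Step~1 and the grids of Step~3 are computed by the algorithm. The other objects in this section serve the analysis.

\head{Step 1: From profits to milestones.} Let $T=\max_j r_j+\sum_j p_j$. Some optimal schedule has integer completion times that are at most $T$, as one sees by running earliest-deadline-first (EDF) with the optimal completion times as deadlines. Let $F=\max_j f_j(r_j+p_j)\le\opt$, and assume $F>0$. For $a=1,\dots,nk$, the $a$th \emph{milestone} of job $j$ is the largest integer $d\in[r_j+p_j,T]$ with $f_j(d)\ge aF/(nk)$, if one exists. Milestones are found by binary search, and equal ones are counted separately. A job \emph{meets} milestone $d$ if it completes by time $d$, and each milestone met is worth $F/(nk)$. Hence, the maximum number $N^*$ of milestones met by a schedule satisfies
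\begin{equation}\label{eq:milestones}
N^*\cdot\frac{F}{nk}\ \ge\ \Big(1-\frac1k\Big)\opt\ .
\end{equation}

An \emph{option} is a pair $(j,d)$, where $d$ is a milestone of $j$, and represents a promise to complete $j$ by time $d$. Its size is $p_j$, its value is the number of milestones of $j$ that are at least $d$, and its \emph{window} is $w(j,d)=[r_j,d+\frac12)$. An option is \emph{inside} an interval if its window is contained in that interval.

By Horn's theorem~\cite{Horn74}, a set of options for distinct jobs is feasible if and only if, for every interval $I$, the options inside $I$ have total size at most $|I|$. In that case EDF keeps all promises. The extra $\frac12$ does not change this condition, since all data are integers. An interval is \emph{standard} if it starts at a release date and ends at the right endpoint of a window. Only standard intervals need to be checked, as an interval can be shrunk to the hull of the windows inside it.

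\head{Step 2: Creating slack.} For a feasible set $S$, the \emph{slack} $\sigma(I)$ is $|I|$ minus the total size of the options of $S$ inside $I$.

\begin{lemma}\label{lem:slack}
There is a feasible set $S$ of value at least $(1-1/k)N^*$ such that, for every interval $I$, the options of $S$ inside $I$ other than the $K$ largest have total size at most $K\sigma(I)$.
\end{lemma}

We fix $S$, identify each of its options $(j,d_j)$ with the job $j$, and record two consequences. For every interval $I$ and every $y>0$:
\begin{itemize}
\item[(S1)] The jobs of $S$ inside $I$ of size at most $y$ have total size at most $K\sigma(I)+Ky$.
\item[(S2)] At most $K+K\sigma(I)/y$ jobs of $S$ inside $I$ have size greater than $y$.
\end{itemize}

\head{Step 3: A random hierarchy.} Let $h$ be the smallest integer with $B^{h-1}\ge T+1$. Independently and uniformly, draw $t\in\{0,\dots,m-1\}$ and a multiple $\theta\in[0,1)$ of $1/(h\gamma)$. For $0\le i\le h$, define a scale and a grid by
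\[
x_i=\gamma^tB^{i-1},\qquad \Gamma_i=\{(\theta+a)x_i : a\in\mathbb Z\}\ .
\]
Note that $Lx_0<1$ and $x_h\ge T+1$.

A window $w=w(j,d)$ is \emph{relevant} if $j\in S$ and $d\ge d_j$. For such a window, let $\sigma_w$ be the minimum slack of an interval containing $w$. The minimum is attained by a standard interval $I_w$, and it is at least $\frac12$ because of the extra half unit. The \emph{level} $\ell_w\in\{1,\dots,h\}$ is the smallest $i$ with $x_i\ge\sigma_w$. The level $\ell_j$ of a job $j\in S$ is that of its own window $w(j,d_j)$.

We now define a tree of half-open intervals, called \emph{cells}. The root is $[0,T+1)$ and has level $h$. The \emph{pins} of a level-$i$ cell $u$ are the jobs of $S$ inside $u$ that have level at most $i$ and size greater than $Lx_{i-1}$. For $i\ge2$, the children of $u$ have level $i-1$ and are formed as follows.
\begin{quote}
{\bf Splitting rule.} Split $u$ at every point of $\Gamma_{i-1}$ that is not interior to the window of a pin of level less than $i$. Hand each such pin down to the child containing its window.
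\end{quote}
A pin of $u$ is \emph{new} if its size is at most $Lx_i$. The other pins of $u$ are exactly those handed down by its parent.

\begin{lemma}\label{lem:cells}
Every level-$i$ cell $u$ lies in an interval of slack at most $5Kx_i$. Consequently, $u$ has at most $2KB$ pins, and the jobs of $S$ inside $u$ of size at most $Lx_i$ have total size at most $9K^2x_i$.
\end{lemma}

A relevant window $w$ is \emph{good} if $\sigma_w>\gamma x_{\ell_w-1}$ and $w$ is contained in a cell of level $\ell_w$. A job of $S$ is good if its own window is good.

\begin{lemma}\label{lem:good}
Each relevant window is good with probability at least $1-2/k$.
\end{lemma}

\head{Step 4: Cutting the hierarchy into layers.} If a job is a new pin of some cell, that cell is its \emph{home}. If a job $j$ is good and $p_j\le Lx_{\ell_j-1}$, its home is the level-$\ell_j$ cell containing its window. These cases are exclusive, and every good job falls into one of them. A job whose home has level $i$ is inside its home and has size at most $Lx_i$.

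A cell is \emph{marked} if it has a new pin. The \emph{rank} of a cell is the number of marked cells among itself and its ancestors. Given $\rho\in\{0,b,\dots,(k-1)b\}$, the \emph{cut cells} are the marked cells whose rank is congruent to $\rho$ modulo $kb$. A job is \emph{kept} if it is good and the rank of its home is not congruent to any of $\rho,\dots,\rho+b-1$ modulo $kb$.

Let $N$ be the number of milestones $d\ge d_j$ of kept jobs $j$ for which $w(j,d)$ is good. Each good job is discarded for exactly one value of $\rho$. Choosing $\rho$ to maximize $N$, Lemmas~\ref{lem:slack} and~\ref{lem:good} give
\begin{equation}\label{eq:N}
\E[N]\ \ge\ \Big(1-\frac1k\Big)^2\Big(1-\frac4k\Big)N^*\ .
\end{equation}
The \emph{allowance} of a level-$i$ cut cell $u$ is $z_u=x_i/B^3$.

\begin{lemma}\label{lem:layers}
Let $u$ be a cell of level $i$.
\begin{enumerate}
\item The allowances of the cut cells at or below $u$ sum to at most $x_{i-1}$.
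\item If $u$ is a cut cell, then the sizes of the kept jobs whose home is strictly below $u$, together with the allowances of the cut cells strictly below $u$, sum to at most $z_u$.
\end{enumerate}
\end{lemma}

\section{A Polynomial-Time Approximation Scheme}\label{sec:ptas}

{\bf Outline.} The algorithm computes the milestones and draws $t$ and $\theta$. It then solves a family of linear programs that search over hierarchies of the kind just described, and rounds their solutions.

\subsection{The linear programs}

{\bf States and nodes.} For the algorithm, a \emph{pin} is an option together with a level in $\{1,\dots,h\}$ and a label, \emph{real} or \emph{phantom}. Phantom pins influence the splitting rule but are never scheduled.

A \emph{state} consists of a level $i$, an interval $u$ (its cell), and a set of inherited pins. A \emph{node} $\nu$ of this state is obtained by adding a possibly empty set of new pins and declaring the node \emph{cut} or \emph{uncut}. The new pins must belong to distinct jobs, lie inside $u$, have levels at most $i$, and have sizes in $(Lx_{i-1},Lx_i]$ that sum to at most $9K^2x_i$. Define
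\[
c_\nu(I)=|I|-\text{(total size of the real pins of $\nu$ inside $I$)}\ .
\]
A standard interval $I\subseteq u$ is \emph{roomy} if $c_\nu(I)\ge\gamma x_{i-1}$. An option inside $u$ is \emph{safe} if every standard interval $I\subseteq u$ containing its window is roomy. We admit only nodes that have at most $2KB$ pins and whose real pins of level exactly $i$ are safe.

If $i\ge2$, we apply the splitting rule to $\nu$. Each resulting cell that contains a release date, with the pins handed down to it, is a \emph{child state}. The \emph{items} of $\nu$ are its real new pins and its \emph{light} options. An option is light if it is safe, has size at most $Lx_{i-1}$, and is not inside a child cell. Finally, $z_\nu=x_i/B^3$ if $\nu$ is cut, and $z_\nu=0$ otherwise.

\head{Layers.} The \emph{layer} under a cut node $\nu_0$ is the following tree. It starts with the child states of $\nu_0$, whose cells are its \emph{top cells}. Below each state we place all of its nodes, and below each uncut node its child states. We retain only nodes whose path in the layer contains at most $kb$ nodes with new pins. Nodes reached by different paths are regarded as distinct, and $\nu_0$ itself does not belong to the layer. The top layer lies under a dummy node $\top$, whose only child state has level $h$, cell $[0,T+1)$ and no pins.

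Within a layer, the \emph{credit} $\mathrm{cr}(o)$ of an item $o=(j,d)$ is the number of milestones $d'\ge d$ of $j$ for which $w(j,d')$ is contained in a top cell.

\head{The program of a layer.} There is a variable $X_\nu\ge0$ for each node and a variable $Y_{\nu o}\ge 0$ for each item $o$ of $\nu$. We set $X_{\nu_0}=1$, write $p_o$ for the size of $o$, and write $\mu\preceq\nu$ if $\mu$ is at or below $\nu$ in the layer. For a node $\nu$ of level $i$, let
\[
\load_\nu(I)=\sum_{\mu\preceq\nu}\Big(z_\mu X_\mu+\sum_{o\text{ inside }I,\ p_o\le Lx_{i-1}}p_oY_{\mu o}\Big)\ .
\]
The program maximizes $\sum_{\nu,o}\mathrm{cr}(o)Y_{\nu o}+\sum_{\nu\text{ cut}}\val(\nu)X_\nu$ subject to the following constraints, where $i$ and $u$ denote the level and cell of $\nu$:
\[
\begin{array}{lll}
\text{(L1)} & \sum_{\mu\text{ a node of }s}X_\mu=X_\nu & \text{for each state $s$ of the layer, with parent $\nu$},\\[3pt]
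\text{(L2)} & Y_{\nu o}=X_\nu & \text{for each real new pin $o$ of $\nu$},\\[3pt]
\text{(L3)} & \sum_{\mu\preceq\nu}\sum_{o\text{ of job }j}Y_{\mu o}\le X_\nu & \text{for each node $\nu$ and job $j$},\\[3pt]
\text{(L4)} & \load_\nu(I)\le(1-\delta)c_\nu(I)X_\nu & \text{for each node $\nu$ and roomy interval $I$},\\[3pt]
\text{(L5)} & \load_\nu(u)\le10K^2x_iX_\nu & \text{for each node $\nu$},\\[3pt]
\text{(L6)} & \sum_\nu\big(z_\nu X_\nu+\sum_op_oY_{\nu o}\big)\le z_{\nu_0} & \text{unless $\nu_0=\top$}.
\end{array}
\]
We let $\val(\nu_0)$ be the optimum of this program, \emph{rounded down to an integer}. Cut nodes whose program is infeasible are deleted. The program under a cut node depends only on its level, cell and pins, so we solve the programs in order of increasing level and store an optimal solution of each.

\begin{lemma}\label{lem:time}
All programs can be constructed and solved in polynomial time.
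\end{lemma}
\begin{proof}
There are $P\le2hn^2k$ possible pins. The size of a pin determines the level at which it is new. Hence, a node of a given layer is determined by its level, a release date in its cell, its cut label, and the at most $2KB\cdot kb$ new pins on its path. Each layer therefore has at most $2hn(P+1)^{2KBkb}$ nodes.

By the splitting rule, an endpoint of a cell containing a release date is $0$, $T+1$, or a point of some $\Gamma_i$ within distance $x_i$ of a release date or of an endpoint of a window. Thus, there are polynomially many possible cells, and polynomially many programs. All coefficients have polynomial bit length, including the values $\val(\nu)$, which are integers.
\end{proof}

\begin{lemma}\label{lem:value}
$\val(\top)\ge N$.
\end{lemma}
\begin{proof}
Turn each cell of Section~\ref{sec:structure} that contains a release date into a node. It has the same pins, a pin is real if its job is kept, and the node is cut if the cell is a cut cell. The cut nodes divide this tree into layers, and a path within a layer has at most $kb$ marked cells.

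Let $w$ be a good window of level $i$, and let $\nu_w$ be the level-$i$ node containing it. Every interval $I\supseteq w$ has $c_{\nu_w}(I)\ge\sigma(I)>\gamma x_{i-1}$, so $w$ is safe at $\nu_w$. Moreover, $w$ is not contained in a child cell, since Lemma~\ref{lem:cells} would then give $\sigma_w\le5Kx_{i-1}$. Together with the bounds of Lemma~\ref{lem:cells}, this shows that all our nodes are admitted.

For each kept job $j$, select its own option at its home. In each layer above that of its home, consider the milestones $d\ge d_j$ for which $w=w(j,d)$ is good and $\nu_w$ belongs to that layer. If there are any, select the earliest one at its node $\nu_w$. This copy is light, because the home of $j$ has a lower level. So every selection is an item.

In each layer, set $X=1$ on our nodes, $Y=1$ on the selections, and all other variables to zero. Constraints (L1)--(L3) clearly hold. Constraint (L5) follows from Lemma~\ref{lem:cells} and Lemma~\ref{lem:layers}(1), and (L6) follows from Lemma~\ref{lem:layers}(2).

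For (L4), let $I$ be roomy at a level-$i$ node $\nu$, and put $x=x_{i-1}$ and $c=c_\nu(I)$. Let $A$ be the total size of the jobs of $S$ inside $I$ of size at most $Lx$. The window of a selected option contains the job's own window, so $\load_\nu(I)\le A+x$ by Lemma~\ref{lem:layers}(1). Pins are larger than $Lx$, so (S1) gives $c\ge A+\sigma(I)\ge(1+1/K)A-Lx$. Since $c\ge\gamma x$,
\[
\load_\nu(I)\le\frac{K}{K+1}\,c+(L+1)x\le(1-\delta)c\ .
\]

Finally, consider a milestone counted by $N$, with window $w$. If $\nu_w$ lies in a layer above the job's home, the milestone is credited to the copy in that layer. Otherwise, $w$ is contained in a top cell of the home's layer, and the milestone is credited to the job's own option. Credits are integers, so induction on the level shows that $\val(\nu_0)$ is at least the total credit selected below $\nu_0$. For $\nu_0=\top$, this total is at least $N$.
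\end{proof}

\subsection{Rounding the linear programs}

{\bf Sampling nodes.} We start at $\top$. Independently for each child state of a sampled node $\nu$, we sample one of its nodes $\mu$, with probability $X_\mu/X_\nu$. On reaching a cut node, we continue in the layer under it, using the stored solution of that layer. The result is a tree $\mathcal T$ of nested cells with at most $nh$ nodes.

\head{Flagging items.} For a node $\nu\in\mathcal T$ and a job $j$, let $\alpha_{\nu j}$ be the sum of $Y_{\mu o}/X_\nu$ over all items $o$ of job $j$ at nodes $\mu$ strictly below $\nu$ in its layer. Independently for each pair $(\nu,j)$, we \emph{flag} at most one item of job $j$ at $\nu$, choosing $o$ with probability
\[
\frac{Y_{\nu o}}{X_\nu(1-\alpha_{\nu j})}\ ,
\]
where $0/0=0$. These probabilities sum to at most one by (L3). A job pinned at $\nu$ is too large to be an item below $\nu$, so real new pins are always flagged. We use two facts.
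\begin{itemize}
\item[(F1)] The flags of a job lie on one path of $\mathcal T$. Every flag except possibly the lowest is light, and its window is not contained in a child cell of its node. In particular, lower flags have earlier deadlines.
\item[(F2)] Given that $\nu$ is sampled, for $\mu\preceq\nu$, the probability that $\mu$ is sampled and its item $o$ is the lowest flag of that job in the layer equals $Y_{\mu o}/X_\nu$.
\end{itemize}
Fact (F1) follows from the definition of items. Fact (F2) follows by induction from the leaves: given that $\mu$ is sampled, job $j$ has a flag strictly below $\mu$ in the layer with probability $\alpha_{\mu j}$.

\head{Testing capacities.} For a level-$i$ node $\nu\in\mathcal T$ and an interval $I$, let $W_\nu(I)$ be the sum of the following two quantities:
\begin{itemize}
\item the total size of the jobs of size at most $Lx_{i-1}$ that have a flag inside $I$ at some node $\mu\preceq\nu$ of the same layer;
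\item for each lower layer sampled beneath $\nu$, the total size of the jobs that have a flag in that layer.
\end{itemize}
By (F2), (L6) and induction on the level, a lower layer under a cut node $\mu$, together with all layers beneath it, contributes at most $z_\mu$ in expectation. Therefore, given the path to $\nu$,
\begin{equation}\label{eq:mean}
\E[W_\nu(I)]\le\load_\nu(I)/X_\nu\ .
\end{equation}

Node $\nu$ \emph{passes} if $W_\nu(I)\le c_\nu(I)$ for all of its roomy intervals $I$. The \emph{test node} of a light flag is its own node. The test node of a flagged pin of level $\ell$ is the level-$\ell$ node of $\mathcal T$ to which it is handed down, possibly the node where it is new. A flag is \emph{valid} if its test node passes. For each job with a valid flag, the algorithm takes the one with the earliest deadline, and it schedules these options by EDF.

\head{Analysis.} We first show that the output is always feasible, and then that tests rarely fail.

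\begin{lemma}\label{lem:feasible}
The options taken by the algorithm are feasible.
\end{lemma}
\begin{proof}
Otherwise, let $I$ be a shortest standard interval that violates Horn's condition. Every interior point of $I$ is interior to the window of a taken option inside $I$. If some point were not, splitting $I$ there would produce a shorter violated interval.

Among the taken options inside $I$, let $o$ have a test node $\nu$ of maximum level $i$, and let $u$ be the cell of $\nu$. Each of these options lies inside a single level-$i$ cell. Hence, no endpoint of $u$ is interior to $I$, so $I\subseteq u$ and all their test nodes are at or below $\nu$. As $o$ is safe at $\nu$, the interval $I$ is roomy.

A taken option inside $I$ is either a pin that was new at or above $\nu$, and hence a real pin of $\nu$, or is counted in $W_\nu(I)$. Since $\nu$ passes, these options have total size at most $(|I|-c_\nu(I))+W_\nu(I)\le|I|$, a contradiction.
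\end{proof}

\begin{lemma}\label{lem:pass}
Condition on the sampled path to a level-$i$ node $\nu$. With probability at least $1-1/k$, every roomy interval $I$ of $\nu$ satisfies $W_\nu(I)+Lx_{i-1}\le c_\nu(I)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t$ and $\theta$. A flag $(j,d)$ \emph{claims} a milestone $d'\ge d$ of job $j$ if $w(j,d')$ is contained in a top cell of the flag's layer.

No milestone is claimed in two layers. Indeed, if it is claimed in some layer, its window lies in a top cell of that layer. By (F1), the window of a flag of $j$ in a higher layer is not contained in this cell, so that flag's deadline is later than the milestone. By (F1) and (F2), the expected number of milestones claimed in a layer is $\sum_{\nu,o}\mathrm{cr}(o)Y_{\nu o}$. Induction on the level now shows that the expected number of claimed milestones is at least $\val(\top)$.

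Fix a milestone of job $j$. The event that a given item of a given node $\nu$ is the \emph{highest} flag claiming this milestone is determined by the path to $\nu$ and by the flags of $j$ at $\nu$ and its ancestors. Condition on this information. There are two cases.
\begin{itemize}
\item If the flag is light, the only conditioned flag that affects $W_\nu$ is the flag itself. Redrawing it changes each $W_\nu(I)$ by at most $Lx_{i-1}$, where $i$ is the level of $\nu$. By Lemma~\ref{lem:pass}, $\nu$ passes with probability at least $1-1/k$.
\item If the flag is a pin, the conditioned flags do not affect the test at its test node. Conditioning further on the path to that node, Lemma~\ref{lem:pass} gives the same bound.
\end{itemize}
When the flag is valid, the milestone is met, by Lemma~\ref{lem:feasible}. So the schedule meets at least $(1-1/k)\val(\top)$ milestones in expectation.

Combining this with Lemma~\ref{lem:value}, \eqref{eq:N} and \eqref{eq:milestones}, the expected profit is at least
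\[
\Big(1-\frac1k\Big)^4\Big(1-\frac4k\Big)\opt\ \ge\ \Big(1-\frac8k\Big)\opt\ \ge\ (1-\epsilon)\opt\ .
\]
By Lemma~\ref{lem:time}, the running time is polynomial, of degree $B^{O(1)}=2^{O(k^2\log k)}$.
\end{proof}

\appendix
\section{Additional Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:slack}}

We use the following theorem of Asinowski et al.~\cite{Asinowski13}. If distinct points are inserted on a line one at a time, they can be colored with $k$ colors so that, at every moment, any $3k-2$ consecutive points include all $k$ colors.

Take a feasible set $S^*$ of value $N^*$ and its EDF schedule, with ties broken by a fixed order. For each job $j\in S^*$, choose a time $m_j$ interior to one of its processing periods, with at least $p_j/3$ of its processing on each side. Insert the points $m_j$ in order of non-increasing size and color them as above. Obtain $S$ by deleting the color class of smallest value, which loses at most $N^*/k$.

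Fix an interval $I$. The jobs of $S$ inside $I$ are processed entirely within $I$, so $\sigma(I)$ is at least the time that deleted jobs are processed in $I$. A deleted job with $m_j\in I$ is processed there for at least $p_j/3$ time units, unless it is pending throughout $I$. There is at most one such exception, since of two jobs pending throughout $I$, the one with lower priority is not processed there.

Let $n(y)$ be the number of jobs of $S^*$ with $m_j\in I$ and $p_j\ge y$. Their points are consecutive at some moment of the insertion process. So at least $\lfloor n(y)/(3k)\rfloor-1\ge(n(y)-6k)/(3k)$ of them are deleted and not exceptional. Hence,
\[
\sigma(I)\ \ge\ \frac1{9k}\int_0^\infty\max\{n(y)-6k,\,0\}\,dy\ .
\]
The integral is the total size of the jobs with $m_j\in I$, other than the $6k$ largest. Every job of $S$ inside $I$ has $m_j\in I$, and the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:cells}}

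If the union of two intervals $I,I'$ is an interval, then
\[
\sigma(I\cup I')\le\sigma(I)+\sigma(I')-\sigma(I\cap I')\le\sigma(I)+\sigma(I')\ .
\]
The root has length at most $x_h$, so suppose $i<h$. Let $a$ be the number of pins handed down to $u$. Each has size greater than $Lx_i$, and its window lies in an interval of slack at most $x_i$. By the splitting rule, removing these windows from $u$ leaves at most $a+1$ intervals with no point of $\Gamma_i$ in their interiors. Each of these has length, and hence slack, at most $x_i$.

The union $U$ of these at most $2a+1$ intervals of small slack is an interval containing $u$, and $\sigma(U)\le(2a+1)x_i$. By (S2), $a\le K+(2a+1)/4$, so $a\le2K$ and $\sigma(U)\le5Kx_i$.

Applying (S2) to $U$ with $y=Lx_{i-1}$ bounds the number of pins by $K+\frac54KB\le2KB$. Applying (S1) with $y=Lx_i$ gives the volume bound $5K^2x_i+4K^2x_i$. \qed

\subsection{Proof of Lemma~\ref{lem:good}}

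Let $q_0=(K+1)\sigma_w$, and let $q_1,q_2,\dots$ be the sizes of the at most $K$ largest jobs of $S$ inside $I_w$. Call $t$ \emph{bad} for a number $q$ if $1/\gamma<q/x_i\le\gamma$ for some $i$. The range $[q/\gamma,\gamma q)$ contains two integer powers of $\gamma$, so at most two values of $t$ are bad for $q$. Thus, with probability at least $1-2(K+2)/m=1-1/k$, the value $t$ is bad for none of $\sigma_w,q_0,q_1,\dots$. Fix such a $t$. Since $\sigma_w>x_{\ell_w-1}$, we get $\sigma_w>\gamma x_{\ell_w-1}$.

For $\ell_w\le i<h$, let $R_i$ be what remains of $I_w$ after removing the open windows of the jobs of $S$ inside $I_w$ of size greater than $Lx_i$. By (S2) there are at most $K$ such jobs, so $R_i$ consists of at most $K+1$ intervals. By feasibility, their windows cover at least their total size. Lemma~\ref{lem:slack} therefore gives
\[
|R_i|\le q_0+\sum_{a\ge1:\ q_a\le Lx_i}q_a\ .
\]
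All jobs of $S$ inside $I_w$ have level at most $\ell_w$. So if $I_w$ lies in a cell of level $i+1$, the removed windows belong to pins of that cell of level at most $i$, and the splitting rule can split $I_w$ only at a point of $\Gamma_i\cap R_i$. It suffices to show that all these intersections are empty with probability at least $1-1/k$.

Every term $q_a$ in the bound on $|R_i|$, including $q_0$, is at most $Lx_i$, and hence at most $x_i/\gamma$ by the choice of $t$. As the scales grow geometrically, $\sum_i|R_i|/x_i\le2(K+1)/\gamma$. An interval of length $y$ meets $\Gamma_i$ with probability at most $y/x_i+1/(h\gamma)$. The probability that some $\Gamma_i$ meets $R_i$ is thus at most $3(K+1)/\gamma\le1/k$. \qed

\subsection{Proof of Lemma~\ref{lem:layers}}

For each marked cell $v$, of level $i'$, fix one new pin and let $\pi_v$ be its size, so that $x_{i'}\le B\pi_v/L$. These pins are distinct jobs. By Lemma~\ref{lem:cells}, the values $\pi_v$ of the marked cells at or below $u$ sum to at most $9K^2x_i$. A cut cell has $z_v\le\pi_v/(LB^2)$, so the sum in part~1 is at most $9K^2x_i/(LB^2)\le x_{i-1}$.

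For part~2, let $R$ be the rank of $u$. Let $A$ be the total size of all jobs, kept or not, whose home is below $u$ and has rank at least $R+b$. By Lemma~\ref{lem:cells}, the jobs with a home at or below a marked cell $v$ of level $i'$ have total size at most $9K^2x_{i'}\le3KB\pi_v$.

For each $R'\in\{R+1,\dots,R+b\}$, every job counted by $A$ has its home at or below a marked cell of rank $R'$ under $u$. Hence $A\le3KB\sum_v\pi_v$, where the sum is over these cells. Adding the $b$ inequalities gives
\[
bA\le3KB\cdot9K^2x_i,\qquad\text{and so}\qquad A\le\frac{27K^3x_i}{B^4}\le\frac{z_u}{2}\ .
\]
Every kept job whose home is strictly below $u$ is counted by $A$. So is the fixed pin of every cut cell $v$ strictly below $u$, and $z_v\le\pi_v$. The sum in part~2 is therefore at most $2A\le z_u$. \qed

\subsection{Proof of Lemma~\ref{lem:pass}}

All probabilities are conditioned on the path to $\nu$. Put $x=x_{i-1}$, $M=20K^2$ and $\lambda=\delta/(40Mx)$.

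\head{A single interval.} We first prove that, for any interval $I$, the variable $W=W_\nu(I)$ satisfies
\begin{equation}\label{eq:mgf}
\E[e^{\lambda W}]\le\exp\big(\lambda(1+\delta/2)\E[W]\big)\ .
\end{equation}
Given $\mathcal T$, the variable $W$ is a sum of independent terms in $[0,Lx]$, one for each pair of a layer and a job. Using $e^y\le1+y+y^2$ for $0\le y\le1$,
\[
\E[e^{\lambda W}\mid\mathcal T]\le\exp\big(\lambda'\,\E[W\mid\mathcal T]\big),\qquad\text{where }\lambda'=\lambda(1+\lambda Lx)\le\lambda(1+\delta/40)\ .
\]

Charge each counted pair to the highest node at or below $\nu$, in the pair's layer, that holds a flag causing it to be counted. Let $\omega_\mu$ be the expected size charged to $\mu$, given $\mathcal T$. Since we charge the highest flag, $\omega_\mu$ depends only on the path from $\nu$ to $\mu$. Moreover, $\E[W\mid\mathcal T]=\sum_\mu\omega_\mu$.

For a state $s$ below $\nu$, let $\Omega_s$ be the sum of $\omega$ over its sampled subtree. Suppose $s$ has level $a$, and let $g_\mu$ be the expectation of $\Omega_s$ given the path to $s$ and given that its node $\mu$ is sampled. The new pins of $\mu$ have total size at most $9K^2x_a$, and by~\eqref{eq:mean} and (L5) everything else contributes at most $10K^2x_a$. Hence $g_\mu\le Mx_a$.

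Let $\beta_a=\prod_{a'=1}^a(1+2\lambda'Mx_{a'})$. For $a\le i-1$ we have $\beta_a\le e^{4\lambda'Mx}\le e^{\delta/5}\le2$. We claim that, given the path to $s$,
\[
\E[e^{\lambda'\Omega_s}]\le\exp\big(\lambda'\beta_a\E[\Omega_s]\big)\ .
\]
Given $\mu$, the subtrees of its child states are independent. By induction on $a$, the conditional expectation of $e^{\lambda'\Omega_s}$ is then at most $e^y$, where $y=\lambda'\beta_{a-1}g_\mu\le2\lambda'Mx_a\le1$. Thus $e^y\le1+(1+2\lambda'Mx_a)y$, and averaging over $\mu$ proves the claim.

Applying the claim to the child states of $\nu$ gives~\eqref{eq:mgf}, since $(1+\delta/40)e^{\delta/5}\le1+\delta/2$. By Markov's inequality,
\begin{equation}\label{eq:tail}
\Pr\big[W>(1+\delta/2)\E[W]+\delta\gamma x/4\big]\le e^{-\lambda\delta\gamma x/4}=e^{-\Omega(K^3)}\ .
\end{equation}

\head{All intervals.} Write $\bar W(I)=\E[W_\nu(I)]$, which is at most $10K^2Bx$ by~\eqref{eq:mean} and (L5). Given a standard interval $I=[r,e)$, let $r'$ be the smallest release date, and $e'$ the largest right endpoint of a window, such that
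\[
\Big\lfloor\frac{\bar W([r',\infty))}{x}\Big\rfloor=\Big\lfloor\frac{\bar W([r,\infty))}{x}\Big\rfloor
\qquad\text{and}\qquad
\Big\lfloor\frac{\bar W([0,e'))}{x}\Big\rfloor=\Big\lfloor\frac{\bar W([0,e))}{x}\Big\rfloor\ .
\]
Then $I'=[r',e')$ contains $I$. If a job is counted for $I'$ but not for $I$, the window of its lowest flag in the layer starts in $[r',r)$ or ends in $(e,e']$. Hence $\bar W(I')\le\bar W(I)+2x$.

At most $(10K^2B+1)^2=e^{O(K^2\log K)}$ distinct intervals $I'$ arise. As $k$ is large, with probability at least $1-1/k$ the event in~\eqref{eq:tail} occurs for none of them. In that case, every roomy interval $I$, with $c=c_\nu(I)\ge\gamma x$, satisfies
\[
W_\nu(I)\le W_\nu(I')\le\Big(1+\frac\delta2\Big)\big((1-\delta)c+2x\big)+\frac{\delta\gamma x}{4}\le c-\frac{\delta c}{4}+3x\le c-Lx\ .
\]
The second inequality uses~\eqref{eq:mean} and (L4), and the last uses $\delta\gamma/4\ge L+3$. \qed

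\end{document}
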